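\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\Def}{\mathsf{Def}}
\newcommand{\Ham}{\mathsf{Ham}}
\newcommand{\Fl}{\mathsf{Fl}}
\newcommand{\cl}{\mathsf{cl}}
\newcommand{\hh}{\mathsf h}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cyc}{\sum_{\mathrm{cyc}}}

\begin{document}

\title{Moduli of coisotropic and generalized complex branes}
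\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the small deformations of a compact coisotropic A-brane, taken modulo Hamiltonian isotopies, form a finite-dimensional complex analytic space. The result holds for every compact brane in every generalized complex manifold, with no assumption on type change. The moduli space is the zero set of a holomorphic map between two Lie algebroid cohomology groups, and its complex structure is canonical. We deduce that formally unobstructed deformations are unobstructed, and we obtain criteria for rigidity and stability. Along the way we show that generalized complex structures can be made real analytic near any compact set.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Kapustin and Orlov \cite{KO} observed that the A-model of a symplectic manifold has more boundary conditions than the Lagrangian ones. The additional \emph{coisotropic branes} are coisotropic submanifolds carrying a line bundle whose curvature makes the characteristic foliation transversely holomorphic. This paper determines the local structure of their moduli space.

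The Lagrangian case shows what to hope for. Near a compact Lagrangian submanifold $S$, Lagrangian submanifolds modulo Hamiltonian isotopy are parametrized by $H^1(S,\RR)$. Flat connections contribute a second copy of this space. Together they form an open subset of the complex vector space $H^1(S,\CC)$.

For a coisotropic submanifold, Oh and Park \cite{OP} constructed an $L_\infty$-algebra which governs the formal deformations. Sch\"atz and Zambon \cite{SZ1,SZ2} showed that its Maurer-Cartan elements are the actual deformations and that, in the compact case, gauge-equivalence is Hamiltonian equivalence. The resulting quotient is in general infinite-dimensional and obstructed \cite{Zambon,OP}, and describing it is posed as a problem in \cite{KimOh} even for concrete examples. Oh and Park regarded it as the classical part of the moduli space of coisotropic branes. Mirror symmetry relates these branes to complexes of coherent sheaves. It thus suggests that their moduli space is much better behaved, namely finite-dimensional and complex analytic.

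Our main result confirms this. We work with branes in generalized complex manifolds \cite{Gu1,Gu2}, which include coisotropic branes and complex submanifolds. A compact brane comes with an elliptic Lie algebroid $\ell$, whose cohomology groups $H^j(\ell)$ are finite-dimensional. We construct a holomorphic map $\kappa$ from a ball in $H^1(\ell)$ to $H^2(\ell)$ and a homeomorphism
$$\frac{\{\text{nearby branes}\}}{\text{Hamiltonian isotopies}}\;\cong\;\kappa^{-1}(0),$$
see Theorems \ref{thm:main} and \ref{thm:moduli}. As in \cite{SZ2}, the isotopies are required to keep the brane close to the original one. The analytic sets attached to neighbouring branes are related by biholomorphisms, which is the content of Theorem \ref{thm:gluing}.

The main difficulty is that the problem is a real one. A brane is a real submanifold with a real two-form, and the equation it satisfies has coefficients which are merely smooth. Elliptic theory applied to this equation produces only the zero set of a smooth map. We proceed in two steps. First we show that the ambient structure can be made real analytic (Theorem \ref{thm:analytic}), so that it extends to a complexification. Then we let the brane, which remains only smooth, move into the complexification. There we impose one half of the brane equation and drop its complex conjugate. The new equation is holomorphic. It has more solutions, but also more symmetries, and we prove that the two effects cancel exactly.
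\\

\noindent{\bf Organization of the paper:}
Section \ref{sec:gc} fixes conventions, and Section \ref{sec:def} formulates the moduli problem. Section \ref{sec:complex} introduces complex branes and solves their deformation equation. Section \ref{sec:moduli} contains the main theorems and their consequences. Section \ref{sec:symp} specializes to coisotropic branes. Real analytic models are constructed in Appendix \ref{app}.
\\

\noindent{\bf Comparison with the literature:}
The cohomology of $\ell$ appears in \cite{KL,Gu2}. Koerber and Martucci \cite{KM} identified $H^1(\ell)$ with the first order deformations, and Collier \cite{Collier} studied the formal deformation functor. For coisotropic branes, Kirchhoff-Lukat and Zambon \cite{KZ1,KZ2} describe the infinitesimal deformations in general and the actual deformations for special classes. Other known cases are complex submanifolds \cite{Kodaira1,Douady} and Lagrangian branes in stable generalized complex manifolds \cite{CG}. When the brane is a point, our theorem says that the complex locus is an analytic set, which is known from \cite{Bailey,BG1}. To our knowledge the general statement is new, already for symplectic manifolds.

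Several of our tools are borrowed. Subsection \ref{sub:kur} and the gauge-fixing follow Kuranishi \cite{Kuranishi}, whose method was applied to transversely holomorphic foliations in \cite{GHS} and to generalized complex structures in \cite{Gu1}. The appendix adapts Malgrange's proof of the Newlander-Nirenberg theorem \cite{Malgrange}. Analyticity near a single point also follows from Bailey's local classification \cite{Bailey}. The idea that a generalized complex structure has an underlying holomorphic object is developed in \cite{BG2}. Proposition \ref{prop:ham} is modelled on \cite[Section 3]{SZ2}.

\section{Generalized complex geometry}\label{sec:gc}

We collect the definitions that we need, following \cite{Gu1,Gu2}.

\begin{remark}
Let $M$ be a manifold of dimension $2n$. Elements of $\TT M=TM\oplus T^*M$ and of its complexification are written $w=X_w+\xi_w$. We use the pairing $\la w,w'\ra=\xi_w(X_{w'})+\xi_{w'}(X_w)$ and the bracket
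$$[X+\xi,Y+\zeta]=[X,Y]+\mathcal L_X\zeta-\iota_Yd\xi .$$
In local coordinates, with $\partial_X$ the componentwise derivative,
\begin{equation}\label{eq:bracket}
\la[w_1,w_2],w_3\ra=\la\partial_{X_1}w_2-\partial_{X_2}w_1,w_3\ra+\la\partial_{X_3}w_1,w_2\ra .
\end{equation}
Both structures are preserved by diffeomorphisms and by the maps $w\mapsto w+\iota_{X_w}d\beta$, where $\beta$ is a real one-form. We call compositions of these \emph{exact isomorphisms}. A real section $z$ of $\TT M$ generates a flow of exact isomorphisms, with Lie derivative $\mathcal L_z=[z,\cdot\,]$.
\end{remark}

\begin{definition}
A {\bf generalized complex structure} is a maximal isotropic subbundle $L\subset\TT M\otimes\CC$ which is closed under the bracket and satisfies $L\cap\bar L=0$.
\end{definition}

\begin{remark}
Let $P$ be the projection onto $\bar L$ along $L$. It satisfies
\begin{equation}\label{eq:P}
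\la Pw,w'\ra+\la w,Pw'\ra=\la w,w'\ra .
\end{equation}
The bundle $L$ is a complex Lie algebroid, with differential $d_L$. Write $z|_L=\la z,\cdot\ra\in\Gamma(L^*)$. For sections $w,w'$ of $L$ one has
\begin{equation}\label{eq:lin}
\la(\mathcal L_zP)w,w'\ra=-\la[z,w],w'\ra=d_L(z|_L)(w,w').
\end{equation}
For a complex function $f$ there is a unique real section $z_f$ with $z_f-df\in\Gamma(L)$, called the \emph{Hamiltonian section} of $f$. Its flow preserves $L$, because $[df,\cdot\,]=0$.
\end{remark}

\begin{definition}
Let $S\subset M$ be a submanifold and $F$ a closed real two-form on $S$. Set
$$\tau=\{X+\xi\in TS\oplus T^*M|_S:\ \xi|_{TS}=\iota_XF\},\qquad \ell=L\cap\tau_\CC .$$
The pair $(S,F)$ is a {\bf brane} if $\ell$ has complex dimension $n$ at every point. Equivalently, $\tau_\CC=\ell\oplus\bar\ell$.
\end{definition}

\begin{remark}
\hspace{0cm}
\begin{enumerate}
\item The bundle $\ell$ is a Lie subalgebroid of $L$ over $S$. We denote its differential by $d_\ell$ and its cohomology by $H^j(\ell)$. Since $\ell\oplus\bar\ell$ projects onto $T_\CC S$, no non-zero real covector on $S$ vanishes on $\ell$. Hence the complex $(\Gamma(\wedge\ell^*),d_\ell)$ is elliptic.
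\item The bracket is often twisted by a closed three-form. This form is exact on a brane, hence on a tubular neighbourhood, where it can be removed. Our local results therefore cover the twisted case too.
\end{enumerate}
\end{remark}

\begin{lemma}\label{lem:H0}
If $S$ is compact and connected, then $H^0(\ell)=\CC$. Moreover $\|dh\|_{L^2}\le c\,\|d_\ell h\|_{L^2}$ for a constant $c$ and all complex functions $h$.
\end{lemma}

\begin{proof}
The space $H^0(\ell)$ is a finite-dimensional algebra of functions. Each of its elements satisfies a polynomial equation, so it takes finitely many values and is constant. The inequality is the elliptic estimate on a complement of the kernel.
\end{proof}

The next result plays the role of a normal form. It is proven in Appendix \ref{app}.

\begin{theorem}\label{thm:analytic}
Let $L$ be a smooth generalized complex structure on a real analytic manifold $M$, and let $D\subset M$ be a compact domain with smooth, possibly empty, boundary. On the interior of $D$, there is an exact isomorphism from $L$ to a real analytic generalized complex structure.
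\end{theorem}

Every manifold has an analytic structure, an analytic embedding in Euclidean space and a complexification $M_\CC$, see \cite{Grauert}. Since our problem is invariant under exact isomorphisms, we may work in the following setting.

\begin{center}
\fbox{\parbox[c]{11.5cm}{\begin{center}
$(M,L)$ is a real analytic generalized complex manifold,\\
$L$, $\bar L$ and $P$ also denote their holomorphic extensions to $M_\CC$,\\
$(S,F)$ is a smooth brane, with $S$ closed and connected.
\end{center}}}
\end{center}

\begin{remark}[on elliptic regularity]\label{rem:reg}
We write $W^r$ for Sobolev spaces, with a fixed integer $r>n+4$. Consider a smooth nonlinear system of order one or two, and a $W^r$-solution at which the linearization has injective principal symbol. We use the following standard facts.
\begin{enumerate}
\item The solution is smooth \cite[Chapter 14]{Taylor}. It is real analytic if the system is \cite{Morrey}.
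\item Suppose the manifold is closed, and that the system and the solution in $W^r$ depend continuously, or smoothly, on a parameter. Then the same holds for the solution in the $C^\infty$-topology.
\end{enumerate}
The second fact follows by iterating the elliptic estimates. An overdetermined system is reduced locally to a determined one by applying the adjoint of its principal part, frozen at a point.
\end{remark}

\section{Deformations of branes}\label{sec:def}

We define the moduli space, and we express Hamiltonian equivalence as a condition on velocities.

\subsection{The deformation problem}

A \emph{configuration} is a pair $x=(\varphi,\alpha)$, where $\varphi\colon S\to M$ is an embedding and $\alpha$ is a real one-form on $S$. We set $F_x=F+d\alpha$. When $F$ is the curvature of a line bundle, $\alpha$ is the change of the connection. Let $\tau_x$ and $\ell_x$ be the subspaces associated to $(\varphi(S),F_x)$. For $w\in\tau_x$ we define the vector $v_w$ on $S$ by $d\varphi(v_w)=X_w$. Configurations carry the $C^\infty$-topology, and $o$ denotes the inclusion together with $\alpha=0$.

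\begin{definition}
The space $\Def(S,F)$ consists of the configurations $x$ for which $(\varphi(S),F_x)$ is a brane. A smooth path $x_\lambda$ in $\Def(S,F)$ is {\bf Hamiltonian} if
\begin{equation}\label{eq:ham}
\dot\varphi=Y_\lambda\circ\varphi+d\varphi(v_\lambda),\qquad \dot\alpha=\varphi^*\zeta_\lambda+\iota_{v_\lambda}F_x ,
\end{equation}
where $Y_\lambda+\zeta_\lambda=z_{f_\lambda}$ for a smooth, compactly supported family of complex functions $f_\lambda$, and $v_\lambda$ is a smooth family of vector fields on $S$.
\end{definition}

\begin{remark}\label{rem:flow}
The vector field $v_\lambda$ only reparametrizes $S$. For given $f_\lambda$ and $v_\lambda$, Equation \eqref{eq:ham} can be solved for any initial configuration $(\varphi,\alpha)$. Let $\phi_\lambda$ be the flow of $Y_\lambda$, let $\psi_\lambda^{-1}$ be the flow of $-v_\lambda$, and put $\beta_\lambda=\int_0^\lambda\phi_\sigma^*\zeta_\sigma\,d\sigma$. Then
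$$\varphi_\lambda=\phi_\lambda\circ\varphi\circ\psi_\lambda,\qquad F_{x_\lambda}=\psi_\lambda^*(F_x+\varphi^*d\beta_\lambda),$$
and $\alpha_\lambda$ is found by integration. We obtain homeomorphisms $\Fl_\lambda$ of the space of configurations, which preserve smooth families and branes.
\end{remark}

\begin{definition}
Let $\cV$ be a neighbourhood of $o$ in $\Def(S,F)$. The {\bf Hamiltonian moduli space} $\mathcal M^{\Ham}_\cV(S,F)$ is the quotient of $\cV$ in which two branes are identified if a Hamiltonian path in $\cV$ joins them.
\end{definition}

Our question is:
\begin{center}
{\em What kind of space is $\mathcal M^{\Ham}_\cV(S,F)$?}
\end{center}
It is answered by Theorem \ref{thm:moduli} in Subsection \ref{sub:main}.

\subsection{Infinitesimal moduli}

A velocity at $x$ is a section $y=(Y,\beta)$ of $V_x=\varphi^*TM\oplus T^*S$. There is a surjection
\begin{equation}\label{eq:surj}
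\varphi^*\TT M\to V_x,\qquad Y+\zeta\mapsto(Y,\varphi^*\zeta).
\end{equation}
Pairing any preimage of $y$ with $\ell_x$ gives the linear form
$$y|_{\ell_x}\colon w\mapsto\xi_w(Y)+\beta(v_w).$$
We abbreviate $(0,dh)$ to $dh$, so that $dh|_\ell=d_\ell h$.

\begin{definition}\label{def:trivial}
Let $(x_\lambda)$ be a smooth family of branes, parametrized by a manifold $\Lambda$. A complex tangent vector $\vartheta\in T_\CC\Lambda$ is {\bf trivial} if the derivative $\vartheta x$ satisfies $(\vartheta x)|_{\ell_x}=dh|_{\ell_x}$ for some complex function $h$ on $S$.
\end{definition}

\begin{proposition}\label{prop:ham}
A smooth path of branes is Hamiltonian if and only if $\partial_\lambda$ is trivial for all $\lambda$.
\end{proposition}

\begin{proof}
The term $(d\varphi(v),\iota_vF_x)$ in \eqref{eq:ham} has a preimage in $\tau_x$, so it vanishes on $\ell_x$. Hence \eqref{eq:ham} gives $\dot x|_{\ell_x}=d(f\circ\varphi)|_{\ell_x}$.

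Conversely, suppose that $\dot x|_{\ell_x}=dh_\lambda|_{\ell_x}$, and normalize $h_\lambda$ to have mean zero. The Laplacians of the algebroids $\ell_{x_\lambda}$ on functions have constant kernel by Lemma \ref{lem:H0}, so $h_\lambda$ depends smoothly on $\lambda$. Choose a compactly supported family $f_\lambda$ with $f_\lambda\circ\varphi_\lambda=h_\lambda$. The difference $\dot x-(Y_\lambda\circ\varphi,\varphi^*\zeta_\lambda)$ is real and vanishes on $\ell_x$, hence on $\ell_x\oplus\bar\ell_x$. Since $\tau_x^\perp=\tau_x$, it has a preimage in $\tau_x$. Thus it equals $(d\varphi(v_\lambda),\iota_{v_\lambda}F_x)$ for a unique $v_\lambda$.
\end{proof}

\section{Complex branes}\label{sec:complex}

In this section we enlarge the deformation problem to a holomorphic one, and solve the latter.

\subsection{Moves}

A \emph{complex configuration} is a pair $x=(\varphi,\alpha)$, where $\varphi\colon S\to M_\CC$ is a smooth map close to the inclusion and $\alpha$ is a complex one-form. Tangent and cotangent spaces of $M_\CC$ are always the holomorphic ones, and $d\varphi$ is extended complex linearly to $T_\CC S$. This extension is injective. The subbundle
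$$\tau_x=\{d\varphi(v)+\xi:\ v\in T_\CC S,\ \varphi^*\xi=\iota_vF_x\}\subset\varphi^*\TT M_\CC$$
is maximal isotropic. For real $x$ it is the complexification of the previous $\tau_x$.

\begin{definition}
A complex configuration is a {\bf complex brane} if $\ell_x=\tau_x\cap\varphi^*L$ has dimension $n$ at every point.
\end{definition}

No condition is imposed on $\tau_x\cap\varphi^*\bar L$. A real configuration is a complex brane exactly when it is a brane. The map \eqref{eq:surj} and Definition \ref{def:trivial} carry over without change.

\begin{remark}
Fix an analytic metric on $M$. Its exponential map extends holomorphically to small complex tangent vectors. Writing $\varphi=\exp\nu$, we identify the complex configurations near $o$ with the small sections $(\nu,\alpha)$ of $V_\CC$, where $V=V_o$. The real configurations are the sections of $V$.

Fix also holomorphic sections $e_1,\dots,e_K$ which span $L$ near $S$. They are obtained by applying $1-P$ to the differentials and gradients of the coordinates of an analytic embedding of $M$. Finally, fix a metric on $S$. We consider three kinds of \emph{moves}.
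\begin{enumerate}
\item[(a)] Let $u\colon S\to\CC^K$ be small, and put $e=\sum u^ae_a$. Let $\varphi_\sigma(p)$ be the integral curve of $\sum u^a(p)X_{e_a}$ starting at $\varphi(p)$. Set
$$u\cdot x=\Big(\varphi_1,\ \alpha+\int_0^1\varphi_\sigma^*\xi_e\,d\sigma\Big).$$
\item[(b)] Let $v$ be a small real vector field on $S$, and let $\psi_\sigma=\exp(\sigma v)\colon S\to S$. Set
$$v\cdot x=\Big(\varphi\circ\psi_1,\ \psi_1^*\alpha+\int_0^1F(\dot\psi_\sigma,d\psi_\sigma\,\cdot\,)\,d\sigma\Big).$$
Then $F_{v\cdot x}=\psi_1^*F_x$.
\item[(c)] For a complex function $k$ on $S$, set $x+dk=(\varphi,\alpha+dk)$.
\end{enumerate}
For a section $g=(u,v)$ of the real vector bundle $A=\CC^K\oplus TS$ we write $g\cdot x=u\cdot(v\cdot x)$.
\end{remark}

The next lemma is the reason why the enlarged problem has enough symmetries. The transport equation in its proof is the one for homotopies of algebroid paths \cite{CF}.

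\begin{lemma}\label{lem:transport}
Let $N$ be a manifold. Let $\varphi_\sigma\colon N\to M_\CC$ be maps, $F_\sigma$ complex two-forms and $e_\sigma$ sections of $\varphi_\sigma^*L$, such that $\dot\varphi=X_e$ and $\dot F=d(\varphi^*\xi_e)$. At each $p\in N$ there are linear isomorphisms
$$(T_\CC N)_p\oplus L_{\varphi_0(p)}\to (T_\CC N)_p\oplus L_{\varphi_\sigma(p)},\qquad (v,w_0)\mapsto(v,w_\sigma),$$
such that the $\sigma$-derivatives of the defects
$$\delta_1=X_w-d\varphi(v),\qquad\delta_2=\varphi^*\xi_w-\iota_vF$$
are linear functions of $\delta_1$. In particular, if $\delta_1$ vanishes for one $\sigma$, then it vanishes identically and $\delta_2$ is constant.
\end{lemma}

\begin{proof}
After subdividing the interval, we may use holomorphic coordinates and a holomorphic frame $X_a+\xi_a$ of $L$, with structure functions $C^c_{ab}$. Let $u^a$ and $w^a$ be the components of $e$ and $w$. Repeated indices are summed. Define $w_\sigma$ by
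$$\dot w^c=v(u^c)-C^c_{ab}u^aw^b .$$
Since $C^c_{ab}X_c=[X_a,X_b]$, we find
$$\dot\delta_1=-u^aw^b[X_a,X_b]+u^aw^b\partial_{X_a}X_b-u^a\partial_{d\varphi(v)}X_a=u^a\partial_{\delta_1}X_a .$$
For $\delta_2$ we use the identities
\begin{align*}
C^c_{ab}\,\xi_c&=\mathcal L_{X_a}\xi_b-\iota_{X_b}d\xi_a,\\
\partial_\sigma(\varphi^*\xi_b)&=u^a\varphi^*\mathcal L_{X_a}\xi_b+\xi_b(X_a)\,du^a,\\
\iota_v\dot F&=v(u^a)\varphi^*\xi_a-\xi_a(d\varphi(v))\,du^a+u^a\varphi^*\iota_{d\varphi(v)}d\xi_a .
\end{align*}
Together with $\xi_b(X_a)=-\xi_a(X_b)$ they give
\[\dot\delta_2=u^a\varphi^*\iota_{\delta_1}d\xi_a-\xi_a(\delta_1)\,du^a .\qedhere\]
\end{proof}

\begin{proposition}\label{prop:moves}
\hspace{0cm}
\begin{enumerate}
\item The result of a move is a complex brane if and only if the original configuration is one.
\item Two families of complex branes which are related by a smooth family of moves have the same trivial vectors.
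\item If $x$ is a complex brane, then $\partial_\sigma$ is trivial along the path $(\sigma g)\cdot x+\sigma\,dk$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) This is clear for (b) and (c). For (a) it follows from Lemma \ref{lem:transport}, since $\ell_x$ is the space of pairs $(v,w)$ with $\delta_1=\delta_2=0$.

(2) We first reformulate triviality. View the family as a map $\Phi\colon S\times\Lambda\to M_\CC$. Consider complex one-forms $\mathbf a$ on $S\times\Lambda$ which restrict to $\alpha_\lambda$ on the slices, and put $\mathbf F=F+d\mathbf a$. Then $(\iota_\vartheta\mathbf F)|_{TS}=\vartheta\alpha-dh$, where $h=\mathbf a(\vartheta)$ can be any function if $\vartheta\ne0$. Since $\ell_x^\perp=\varphi^*L+\tau_x$, the velocity $\vartheta x-dh$ vanishes on $\ell_x$ exactly when it lies in the image of $\varphi^*L+\tau_x$ under \eqref{eq:surj}. So $\vartheta$ is trivial if and only if, for some $\mathbf a$, there are at each point of the slice a lift $v$ of $\vartheta$ and an element $w\in L$ with
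\begin{equation}\label{eq:total}
X_w=d\Phi(v),\qquad(\Phi^*\xi_w-\iota_v\mathbf F)|_{TS}=0 .
\end{equation}
The formulas for the moves make sense on $S\times\Lambda$, and they induce bijections on the admissible forms $\mathbf a$. Condition \eqref{eq:total} is preserved, in both directions, by (a) because of Lemma \ref{lem:transport}. Move (b) pulls back $\Phi$ and $\mathbf F$ by a diffeomorphism over $\Lambda$, and move (c) does not change them.

(3) Apply (2) to the constant family.
\end{proof}

\begin{remark}\label{rem:natural}
Condition \eqref{eq:total} is natural under exact isomorphisms and reparametrizations. Solving \eqref{eq:ham} on $S\times\Lambda$, we see that the maps $\Fl_\lambda$ preserve trivial vectors too.
\end{remark}

\subsection{The Maurer-Cartan equation}\label{sub:MC}

Choose a complement $G$ to $\ell$ in $L|_S$. For a complex configuration $x$ near $o$, identify $\TT M_\CC|_S$ with $\varphi^*\TT M_\CC$ by means of the fibre derivative of $\exp$. Set
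$$G_x=(1-P)G\subset\varphi^*L,\qquad \ell'_x=\tau_x\cap G_x^\perp .$$
Since $G_x\cap\tau_x=0$, this intersection is transverse and has dimension $n$. It contains $\ell_x$, and $\ell'_o=\ell$. A fixed complex linear projection onto $\ell$ identifies $\ell'_x$ with $\ell$. By \eqref{eq:P}, the formula
$$E(x)(b,b')=\la Pb,b'\ra,\qquad b,b'\in\ell'_x,$$
defines a section $E(x)$ of $\wedge^2\ell^*$. Its value at $p$ depends smoothly on $p$ and holomorphically on the $1$-jet of $x$ at $p$.

\begin{proposition}\label{prop:E}
\hspace{0cm}
\begin{enumerate}
\item $x$ is a complex brane if and only if $E(x)=0$.
\item The linearization of $E$ at $o$ is $y\mapsto d_\ell(y|_\ell)$.
\item There are first order linear operators $B_x\colon\Gamma(\wedge^2\ell^*)\to\Gamma(\wedge^3\ell^*)$, with coefficients depending continuously on the $2$-jet of $x$, such that $B_o=d_\ell$ and $B_xE(x)=0$.
\end{enumerate}
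\end{proposition}

\begin{proof}
(1) For $b\in\ell'_x$ we have $Pb\in\bar L\cap G_x^\perp$. The pairing of this space with $\ell'_x$ is perfect, because it is so at $o$. Hence $E(x)=0$ means that $\ell'_x\subset L$, that is, $\ell_x=\ell'_x$.

(2) By complex linearity we may assume that $y$ is real. Then it is induced by a real section $z$ of $\TT M$. Move $o$ by the flow of $z$, and pull everything back by this flow. Now $\tau$ is fixed, while $P$ varies with derivative $\mathcal L_zP$. The form $\la P\cdot,\cdot\ra$ vanishes on all of $\tau_\CC=\ell\oplus\bar\ell$, so the variation of $\ell'_x$ does not contribute. The claim follows from \eqref{eq:lin}.

(3) By a partition of unity, it suffices to construct $B_x$ locally. Use holomorphic coordinates on $M_\CC$, and consider the trilinear form
$$\Theta(w_1,w_2,w_3)=\cyc\la(\partial_{X_1}P)w_2,w_3\ra .$$
It is alternating, since $\partial_XP$ is skew by \eqref{eq:P}. For a section $w$ of $L$ we have $(\partial_XP)w=-P\partial_Xw$. Hence, for sections $w_i$ of $L$ and $c\in\bar L$, Equation \eqref{eq:bracket} gives
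\begin{equation}\label{eq:theta}
\begin{aligned}
\Theta(w_1,w_2,w_3)&=-\la[w_1,w_2],w_3\ra=0,\\
\Theta(w_1,w_2,c)&=\la\partial_{X_1}w_2-\partial_{X_2}w_1,c\ra-\la[w_1,w_2],c\ra .
\end{aligned}
\end{equation}
A local frame of $\ell$ induces one of $\ell'_x$. Let $b_1,b_2,b_3$ be members of it, and put $v_i=v_{b_i}$ and $b_i^+=b_i-Pb_i$. Differentiating the relations $\varphi^*\xi_{b_i}=\iota_{v_i}F_x$ yields
$$\cyc\la v_1(b_2),b_3\ra=dF_x(v_1,v_2,v_3)=0 .$$
Using this and \eqref{eq:P}, we obtain
\begin{equation}\label{eq:bianchi}
\cyc v_1\la Pb_2,b_3\ra=\Theta(b_1,b_2,b_3)-\cyc\la v_1(b_2)-v_2(b_1),Pb_3\ra .
\end{equation}
Given $\varepsilon\in\Gamma(\wedge^2\ell^*)$, define $c_i\in\bar L\cap G_x^\perp$ by $\la c_i,\cdot\ra=\varepsilon(b_i,\cdot)$ on $\ell'_x$. Define the components of $B_x\varepsilon$ in our frame by
\begin{align*}
B_x\varepsilon(b_1,b_2,b_3)={}&\cyc\Big(v_1\big(\varepsilon(b_2,b_3)\big)+\la v_1(b_2)-v_2(b_1),c_3\ra\Big)\\
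&-\Theta(c_1,b_2,b_3)-\Theta(b_1^+,c_2,b_3)-\Theta(b_1^+,b_2^+,c_3).
\end{align*}
For $\varepsilon=E(x)$ we have $c_i=Pb_i$. The second line is then $-\Theta(b_1,b_2,b_3)$, because $\Theta$ vanishes on $L$. So \eqref{eq:bianchi} says that $B_xE(x)=0$. For $x=o$ we have $b_i^+=b_i$, and by \eqref{eq:theta} the formula becomes
\[\cyc\Big(v_1\big(\varepsilon(b_2,b_3)\big)+\varepsilon(b_3,[b_1,b_2])\Big)=d_\ell\varepsilon(b_1,b_2,b_3).\qedhere\]
\end{proof}

\subsection{The Kuranishi space}\label{sub:kur}

Let $V_0$ be the kernel of $V_\CC\to\ell^*$, and choose a complex splitting $V_\CC=V_0\oplus\ell^*$. Small sections of $\ell^*$ then become complex configurations. Choose a Hermitian metric on $\ell$. Let $d_\ell^*$, $\Delta^{-1}$ and $\hh$ be the adjoint, the Green operator and the harmonic projection. We identify $H^j(\ell)$ with the space of harmonic forms.

\begin{proposition}\label{prop:kur}
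There are a ball $\mathbb B\subset H^1(\ell)$ around $0$ and a smooth family $s_t\in\Gamma(\ell^*)$, holomorphic in $t\in\mathbb B$, with $s_0=0$, $d_\ell^*s_t=0$ and $\hh s_t=t$, such that:
\begin{enumerate}
\item The holomorphic map $\kappa(t)=\hh E(s_t)\in H^2(\ell)$ and its derivative vanish at $0$. The section $s_t$ is a complex brane if and only if $\kappa(t)=0$.
\item Every $W^r$-small section $s$ of $\ell^*$ with $E(s)=0$ and $d_\ell^*s=0$ equals $s_{\hh s}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $\mathcal K(s)=s+\Delta^{-1}d_\ell^*\big(E(s)-d_\ell s\big)$ is holomorphic near $0$ in $W^r(\ell^*)$, and its derivative at $0$ is the identity. Put $s_t=\mathcal K^{-1}(t)$. Applying $\hh$, $d_\ell^*$ and $d_\ell^*d_\ell$ to $\mathcal K(s_t)=t$ gives
$$\hh s_t=t,\qquad d_\ell^*s_t=0,\qquad d_\ell^*E(s_t)=0 .$$
In particular $s_t$ solves the elliptic system $d_\ell^*E(s)+d_\ell d_\ell^*s=0$, so the family is smooth. The derivative of $\kappa$ at $0$ is $\hh d_\ell=0$.

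Suppose $\kappa(t)=0$, and write $E=E(s_t)$. It is coclosed and has no harmonic part. The elliptic estimate and Proposition \ref{prop:E}(3) give
$$\|E\|_{W^1}\le c\,\|d_\ell E\|_{L^2}=c\,\|(B_o-B_{s_t})E\|_{L^2}\le\tfrac12\|E\|_{W^1},$$
if $\mathbb B$ is small. Hence $E=0$. The converse is clear. For (2), note that such a section satisfies $\mathcal K(s)=s-\Delta^{-1}d_\ell^*d_\ell s=\hh s$.
\end{proof}

We call the analytic set $Z=\kappa^{-1}(0)$ the \emph{Kuranishi space} of the brane.

\section{Hamiltonian moduli}\label{sec:moduli}

We now compare $Z$ with the real moduli problem.

\subsection{Technical lemmata}

We show that moves can make a complex configuration real, and that they can bring a complex brane into the family $s_t$.

\begin{remark}\label{rem:space}
The linearization of $g\mapsto g\cdot o$ is the real linear bundle map
$$a\colon A\to V_\CC,\qquad a(u,v)=(X_e+v,\ \xi_e|_{TS}+\iota_vF),\qquad e=\textstyle\sum u^ae_a .$$
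Since $\tau_\CC=\ell+\tau$, we have $L+\tau=L+\tau_\CC=\ell^\perp$, so the image of $a$ is $V_0$. Since $L+\TT M=\TT M\otimes\CC$, the map $\operatorname{Im}\circ\,a\colon\CC^K\to V$ is onto.

The one-form of $g\cdot x$ involves first derivatives of $g$. This loss of a derivative disappears modulo exact forms. Indeed, let $\cX=W^r(V_\CC)/dW^{r+1}$. By Hodge theory, an element of $\cX$ amounts to a section $\nu$ of class $W^r$, a harmonic one-form, and an exact two-form $d\alpha$ of class $W^{r-1}$. For a smooth $x$, the component $\nu$ of $g\cdot x$ is a smooth function of the value of $g$. Both the one-form and $F_{g\cdot x}$ are smooth functions of the $1$-jet of $g$, because $F_{v\cdot x}=\psi_1^*F_x$ and
$$F_{u\cdot x}=F_x+\int_0^1\sum\big(du^a\wedge\varphi_\sigma^*\xi_{e_a}+u^a\varphi_\sigma^*d\xi_{e_a}\big)\,d\sigma .$$
Therefore $g\mapsto[g\cdot x]$ is a smooth map from a neighbourhood of $0$ in $W^r(A)$ to $\cX$. This map and its derivatives depend continuously on $x$, and smoothly in smooth families. So the implicit function theorem applies, with $x$ as a parameter.
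\end{remark}

\begin{lemma}\label{lem:real}
For every complex configuration $x$ near $o$ there are smooth $u$ and $k$ such that $R(x)=u\cdot x+dk$ is real. They depend continuously on $x$ and smoothly in families, and they vanish if $x$ is real.
\end{lemma}

\begin{proof}
Choose a real subbundle of $S\times\CC^K$ which $\operatorname{Im}\circ\,a$ identifies with $V$. Let $u=(Y,\beta)$ range over its $W^r$-sections with $d^*\beta=0$. The equation $\operatorname{Im}[u\cdot x]=0$ takes values in $W^r(V)/dW^{r+1}$. Its linearization at $u=0$, $x=o$ is the isomorphism $(Y,\beta)\mapsto(Y,[\beta])$. So it has a unique small solution, which is zero for real $x$.

The solution satisfies the first order system
$$\nabla\operatorname{Im}\nu(u\cdot x)=0,\qquad\operatorname{Im}F_{u\cdot x}=0,\qquad d^*\beta=0,$$
where $\nabla$ is any connection. At $u=0$, $x=o$ its symbol at a covector $\eta\neq0$ is $(\eta\otimes Y,\ \eta\wedge\beta,\ -\la\eta,\beta\ra)$. This is injective, and remains so nearby. Remark \ref{rem:reg} gives the regularity of $u$. The imaginary part of the one-form of $u\cdot x$ is exact. We remove it by adding $dk$, with $k$ imaginary and of mean zero.
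\end{proof}

\begin{lemma}\label{lem:gauge}
There is a continuous map $\cl$ from a neighbourhood of $o$ in the complex configurations to $\mathbb B$, smooth on smooth families, with the following properties.
\begin{enumerate}
\item Its derivative at $o$ is $y\mapsto\hh(y|_\ell)$, and $\cl(s_t)=t$ for small $t$.
\item If $x$ is a complex brane, then $\cl(x)\in Z$ and $s_{\cl(x)}=g\cdot x+dk$. Here $g$ and $k$ are smooth, depend continuously on $x$ and smoothly in families of complex branes, and vanish for $x=o$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a real subbundle $A_0\subset A$ which $a$ identifies with $V_0$. We solve
$$[g\cdot x]=[s]\ \text{ in }\cX,\qquad g\in W^r(A_0),\quad s\in W^r(\ell^*),\quad d_\ell^*s=0 .$$
The linearization at the origin is $(g,s)\mapsto[a(g)-s]$. It is surjective: given $y$, write $y|_\ell=d_\ell h-s$ with $s$ coclosed, so that $y-dh+s$ lies in $V_0$. It is injective: if $a(g)-s=dh$, then $-s=d_\ell h$, so $s=0$. Then $h$ is constant by Lemma \ref{lem:H0}, and $g=0$. We obtain a unique small solution $(g,s)$, and we set $\cl(x)=\hh s$. Property (1) follows from the linearized equation and from uniqueness.

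Let $x$ be a complex brane. Proposition \ref{prop:moves}(1) applies to moves of class $W^r$, with the same proof. So $E(s)=0$, and $s=s_{\cl(x)}$ by Proposition \ref{prop:kur}. Hence $g$ solves the first order system
$$\nabla\nu(g\cdot x)=\nabla\nu(s),\qquad F_{g\cdot x}=F_s,$$
whose coefficients are smooth. At the origin its symbol is $(\eta\otimes Y,\ \eta\wedge\beta)$, where $(Y,\beta)=a(g)\in V_0$. If this vanishes, then $Y=0$ and $\beta$ is a multiple of $\eta$ which vanishes on $\ell$. Ellipticity of $\ell$ forces $\beta=0$. So the symbol is injective, and Remark \ref{rem:reg} applies. Finally, we normalize $k$ to have mean zero.
\end{proof}

\begin{lemma}\label{lem:dir}
For a smooth family of complex branes near $o$, a vector $\vartheta\in T_\CC\Lambda$ is trivial if and only if $\vartheta(\cl\circ x)=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:gauge} and Proposition \ref{prop:moves}(2), we may replace the family by $s=s_{\cl(x)}$. Suppose $\vartheta(\cl\circ x)=0$. Since $s_t$ is holomorphic in $t$, we get $\vartheta s=0$. Since $\exp$ is fibrewise holomorphic, the corresponding velocity is zero, and $\vartheta$ is trivial.

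Conversely, suppose that $\vartheta$ is trivial. The composition $\ell^*\subset V_\CC\cong V_s\to\ell_s^*$ is an isomorphism for small $s$. So triviality reads $\vartheta s=D_sh$, where $D_s$ is $d$ followed by a bundle map, and this bundle map tends to the one defining $d_\ell$ as $s\to0$. Since $\vartheta s$ is coclosed, it is orthogonal to $d_\ell h$. With Lemma \ref{lem:H0} we get
$$\|d_\ell h\|^2_{L^2}=\big(d_\ell h,(d_\ell-D_s)h\big)_{L^2}\le\tfrac12\|d_\ell h\|_{L^2}^2$$
for small $s$. Hence $h$ is constant, $\vartheta s=0$, and $\vartheta(\cl\circ x)=\hh(\vartheta s)=0$.
\end{proof}

\subsection{Hamiltonian moduli space $=$ Kuranishi space}\label{sub:main}

The three lemmata combine to give the main result.

\begin{theorem}\label{thm:main}
Let $(S,F)$ be a closed connected brane in a smooth generalized complex manifold. There are
\begin{itemize}
\item a ball $\mathbb B\subset H^1(\ell)$ and a holomorphic map $\kappa\colon\mathbb B\to H^2(\ell)$ with $\kappa(0)=0$ and $d\kappa(0)=0$,
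\item a smooth family of configurations $(x_t)_{t\in\mathbb B}$ with $x_0=o$,
\item an open neighbourhood $\cU$ of $o$ in the configurations and a continuous map $\cl\colon\cU\to\mathbb B$, smooth on smooth families,
\end{itemize}
such that the following holds for $Z=\kappa^{-1}(0)$.
\begin{enumerate}
\item $x_t$ is a brane if and only if $t\in Z$. In that case $x_t\in\cU$ and $\cl(x_t)=t$.
\item For a smooth family of branes in $\cU$, a complex vector $\vartheta$ is trivial if and only if $\vartheta(\cl\circ x)=0$. In particular, a path of branes in $\cU$ is Hamiltonian if and only if $\cl$ is constant along it.
\item Every brane $x\in\cU$ has $\cl(x)\in Z$, and is joined to $x_{\cl(x)}$ by a Hamiltonian path $\gamma_x$. This path depends continuously on $x$, and $\gamma_o$ is constant.
\end{enumerate}
The neighbourhood $\cU$ can be taken arbitrarily small.
\end{theorem}

\begin{proof}
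By Theorem \ref{thm:analytic} we may assume that $L$ is analytic. Put $x_t=R(s_t)=u\cdot s_t+dk$. Take a small open neighbourhood $\cU_0$ of $o$ in the complex configurations. Shrink $\mathbb B$ so that the paths $(\sigma u)\cdot s_t+\sigma\,dk$, which join $s_t$ to $x_t$, lie in $\cU_0$. Let $\cU$ consist of the real configurations in $\cU_0\cap\cl^{-1}(\mathbb B)$.

The first claim of (1) follows from Propositions \ref{prop:moves}(1) and \ref{prop:kur}. For $t\in Z$, the map $\cl$ is constant along the above path, by Proposition \ref{prop:moves}(3) and Lemma \ref{lem:dir}. So $\cl(x_t)=\cl(s_t)=t$.

Statement (2) is Lemma \ref{lem:dir} together with Proposition \ref{prop:ham}.

For (3), take $g$ and $k$ from Lemma \ref{lem:gauge}, and set
$$\gamma_x(\sigma)=R\big((\sigma g)\cdot x+\sigma\,dk\big).$$
This is a path of real configurations from $R(x)=x$ to $R(s_{\cl(x)})=x_{\cl(x)}$. It arises from a constant path by smooth families of moves. By Proposition \ref{prop:moves} it consists of branes and $\partial_\sigma$ is trivial. By Proposition \ref{prop:ham} it is Hamiltonian.
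\end{proof}

\begin{theorem}\label{thm:moduli}
Let $(S,F)$ be a closed connected brane in a generalized complex manifold. There are arbitrarily small neighbourhoods $\cV$ of $o$ in $\Def(S,F)$ for which $\cl$ induces a homeomorphism
$$\mathcal M^{\Ham}_\cV(S,F)\;\cong\;Z=\{t\in\mathbb B:\kappa(t)=0\},$$
for a suitable ball $\mathbb B\subset H^1(\ell)$.
\end{theorem}

\begin{proof}
Let $\cV$ be the set of branes which are joined to some $x_t$ by a Hamiltonian path in $\cU$. It is a neighbourhood of $o$ by Theorem \ref{thm:main}(3). A Hamiltonian path in $\cU$ which meets $\cV$ lies in $\cV$. By (1) and (2), the continuous maps induced by $\cl$ and by $t\mapsto x_t$ are mutually inverse.
\end{proof}

\subsection{Change of base point}

Theorem \ref{thm:main} applies to every $y\in\Def(S,F)$. We denote the resulting objects by $Z^y$, $x^y$ and $\cl^y$, and we regard $Z^y$ as a reduced complex space.

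\begin{theorem}\label{thm:gluing}
For every brane $y$ near $o$ there is a unique biholomorphism of germs $c\colon(Z^y,0)\to(Z,\cl(y))$ such that $\cl=c\circ\cl^y$ on the branes near $y$. In particular the germ $(Z,0)$ is independent of all choices.
\end{theorem}

\begin{proof}
Assume that $\gamma_y$ lies in $\cU$. We must have $c=\cl\circ x^y$. A brane $x$ near $y$ is joined to $x^y_{\cl^y(x)}$ by a short Hamiltonian path, so indeed $\cl(x)=c(\cl^y(x))$.

Let $\Fl_\sigma$ be the maps of Remark \ref{rem:flow} which generate $\gamma_y$. For $t\in Z$ near $\cl(y)$, set $c'(t)=\cl^y(\Fl_1^{-1}x_t)$. The Hamiltonian path $\Fl_\sigma\Fl_1^{-1}x_t$ is close to $\gamma_y$, so it lies in $\cU$. Hence $c(c'(t))=\cl(\Fl_1^{-1}x_t)=t$. For a brane $x$ near $y$, the path $\Fl_\sigma^{-1}\gamma_x(\sigma)$ stays near $y$. It is Hamiltonian by Remark \ref{rem:natural} and Proposition \ref{prop:ham}, because its velocity is a sum of two trivial ones. Hence $\cl^y(x)=c'(\cl(x))$. So $c$ and $c'$ are mutually inverse.

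By Theorem \ref{thm:main}(1) and (2), the vectors of type $(0,1)$ on the regular part of $Z^y$ are trivial for the family $x^y$. By (2) again, they annihilate $c$. Thus $c$ is holomorphic on the regular part, and it is the restriction of a smooth map on the ambient ball. A function with these two properties on a reduced analytic set is holomorphic, by the theorem of Malgrange and Spallek \cite{Spallek}. The same argument applies to $c'$.
\end{proof}

\begin{remark}
In other words, the Hamiltonian equivalence classes foliate $\Def(S,F)$. The local transversals are finite-dimensional complex spaces, and the transition maps are holomorphic. We make no claim that the global space of leaves is Hausdorff.
\end{remark}

\subsection{Consequences}

\begin{corollary}
Let $(S,F)$ be a closed connected brane.
\begin{enumerate}
\item The space $\Def(S,F)$ is locally path-connected.
\item If $H^1(\ell)=0$, every nearby brane is Hamiltonian equivalent to $o$.
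\item If $H^2(\ell)=0$, the moduli space is a ball in $H^1(\ell)$. Moreover, every generalized complex structure $L'$ which is $C^\infty$-close to $L$ has a brane close to $(S,F)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Since analytic sets are locally path-connected, everything except the last sentence follows from Theorems \ref{thm:main} and \ref{thm:moduli}.

For real configurations, Subsection \ref{sub:MC} does not use analyticity. With the projection of $L'$ in place of $P$, it yields a map $E'$ and operators $B'_x$ close to $d_\ell$. They satisfy $B'_xE'(x)=0$, and the zeros of $E'$ are the branes of $L'$. Identify $\ell^*$ with a real subbundle of $V$ which maps isomorphically onto it. By the implicit function theorem, the equation $s+\Delta^{-1}d_\ell^*(E'(s)-d_\ell s)=0$ has a small solution. The proof of Proposition \ref{prop:kur} shows that it is smooth and that $E'(s)=0$.
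\end{proof}

Call $y\in\Gamma(V)$ \emph{formally unobstructed} if it is the velocity at $o$ of a path of configurations $x_\lambda$ for which $\tau_{x_\lambda}\otimes\CC$ is $P$-invariant to infinite order at $\lambda=0$. By Borel's lemma, this means that $y$ extends to a formal power series solution of the brane equation.

\begin{corollary}\label{cor:formal}
Every formally unobstructed $y$ is the velocity of a smooth path of branes. So is every $y$ for which $y|_\ell$ is closed and its class is the velocity at $0$ of a smooth path in $Z$.
\end{corollary}

\begin{proof}
We begin with the second claim. The path in $Z$ gives a path of branes with some velocity $y'$. By Proposition \ref{prop:E}(2) and Lemma \ref{lem:gauge}(1), the form $(y-y')|_\ell$ is exact. As in Proposition \ref{prop:ham}, $y-y'$ is then the right-hand side of \eqref{eq:ham} at $o$, for some $f$ and $v$. Applying the corresponding maps $\Fl_\lambda$ to the path changes its velocity to $y$.

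For the first claim, observe that $|E(x)|$ at a point is comparable to the least norm of $(v,w)\mapsto(\delta_1,\delta_2)$ on an $n$-dimensional space of pairs $(v,w)$. Indeed, the pairs $(v_b,b-Pb)$ with $b\in\ell'_x$ give one inequality. Conversely, a space on which this norm is a small number $\epsilon$ projects to an $n$-plane in $L\subset G_x^\perp$. This plane is within $O(\epsilon)$ of $\tau_x$, hence of $\ell'_x$. Lemma \ref{lem:transport} therefore gives $\|E(g\cdot x)\|_{C^0}\le c\,\|E(x)\|_{C^0}$ for small $g$.

Now let $x_\lambda$ be a path as in the definition, so that $E(x_\lambda)$ is flat at $\lambda=0$. Let $s(\lambda)$ be the smooth path in $W^r(\ell^*)$ given by the proof of Lemma \ref{lem:gauge}. Then $E(s(\lambda))$ is flat too. Hence so are $\mathcal K(s(\lambda))-\cl(x_\lambda)$ and $\kappa(\cl(x_\lambda))$. The Taylor series of $\cl(x_\lambda)$ is thus a formal solution of the analytic equation $\kappa=0$. By Artin's approximation theorem \cite{Artin}, there is a convergent solution which agrees with it to first order. Now apply the second claim.
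\end{proof}

\section{The symplectic case}\label{sec:symp}

Let $(M,\omega)$ be symplectic, and let $L=\{X-\ii\,\iota_X\omega\}$.

\begin{remark}
For a pair $(C,F)$, the bundle $\ell$ is the kernel of the complex two-form $F+\ii\,\omega|_C$. The branes are exactly those of Kapustin and Orlov \cite{KO,Gu2}: $C$ is coisotropic, and $F+\ii\,\omega|_C$ is a transversely holomorphic symplectic form for its characteristic foliation. One has $H^j(\ell)=H^j(C,\mathcal O)$, where $\mathcal O$ is the sheaf of leafwise constant, transversely holomorphic functions \cite{KL}.

For $f=k+\ii h$, the Hamiltonian section is $z_f=X_h+dk$, where $\iota_{X_h}\omega=dh$. So a Hamiltonian path moves $C$ by a Hamiltonian isotopy, as in \cite{SZ2}, and carries the connection along up to gauge transformations.
\end{remark}

\begin{corollary}
Let $(C,F)$ be a closed connected coisotropic brane. The nearby branes, modulo Hamiltonian isotopies and gauge transformations, form the zero set of a holomorphic map from a ball in $H^1(C,\mathcal O)$ to $H^2(C,\mathcal O)$.
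\end{corollary}

For a Lagrangian submanifold we have $\mathcal O=\CC$, and we recover a ball in $H^1(C,\CC)$. In general the moduli space can be obstructed, and it can be far smaller than that of the underlying submanifold.

\begin{example}
Let $(N,\Omega)$ be a projective K3 surface with a holomorphic symplectic form. Let $\pi\colon C\to N$ be the circle bundle of an ample line bundle, with a connection form $\theta$ whose curvature has type $(1,1)$. Embed $(C,\pi^*\operatorname{Im}\Omega)$ as a hypersurface in a symplectic six-manifold \cite{Gotay}, and put $F=\pi^*\operatorname{Re}\Omega$. This is a brane, with $\mathcal O=\pi^{-1}\mathcal O_N$. Since $H^1(N,\mathcal O_N)=0$, the Gysin sequence shows that $H^1(C,\mathcal O)$ is the line spanned by $\theta|_\ell$.

Suppose that $\kappa$ vanishes identically. By Corollary \ref{cor:formal} there is a path of branes with velocity $(0,\theta)$. Along it the form
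$$F_{x_\lambda}+\ii\,\varphi_\lambda^*\omega=\pi^*\Omega+\lambda\,d\theta+\lambda^2d\beta+O(\lambda^3)$$
has rank two, so its square vanishes. Hence $(d\theta)^2+2\pi^*\Omega\wedge d\beta=0$. Multiply by $\theta$ and integrate. The second term drops out, because $d\theta\wedge\pi^*\Omega=0$. We get $\int_C\theta\wedge(d\theta)^2=0$, which contradicts ampleness.

So $\kappa$ is a non-zero holomorphic map of one variable, and $Z$ is a point. Every nearby brane is therefore Hamiltonian equivalent to $(C,F)$, although there are non-trivial first order deformations. By contrast, every nearby hypersurface is coisotropic, and the formal tangent space to the moduli space of \cite{SZ2} is $C^\infty(N)$.
\end{example}

\appendix

\section{Real analytic models}\label{app}

We prove Theorem \ref{thm:analytic}. The idea is to impose a gauge condition with analytic coefficients which, together with integrability, forms an elliptic system.

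\begin{proof}[Proof of Theorem \ref{thm:analytic}]
Fix an analytic metric on $M$. It induces a Hermitian metric on $\TT M\otimes\CC$. By means of an analytic embedding of $M$ and the Weierstrass theorem, smooth sections of the bundles below can be approximated on $D$, with derivatives, by analytic ones.

Let $J$ be the real skew endomorphism of $\TT M$ with $J^2=-1$ whose $\ii$-eigenbundle is $L$. Approximate it near $D$ by an analytic skew endomorphism $J'$, and put $J_0=J'(-J'^2)^{-1/2}$. The $\ii$-eigenbundle $L_0$ of $J_0$ is analytic, maximal isotropic and as $C^0$-close to $L$ as we wish. It need not be integrable. Define $d_0$ on $\Gamma(\wedge L_0^*)$ by the Cartan formula, with the bracket projected to $L_0$, and let $d_0^*$ be its formal adjoint. Both have analytic coefficients. The symbol of $d_0$ at a real covector $\eta\ne0$ is the exterior product with $\eta_0=\eta|_{L_0}\neq0$.

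Let $z=Y+\zeta$ be a small real section of $\TT M$ over $D$ which vanishes on $\partial D$. Then $\phi=\exp(Y)$ is a diffeomorphism of $D$, and
$$L_z=\{X+\phi^*\xi-\iota_Xd\zeta:\ d\phi(X)+\xi\in L\}$$
is related to $L$ by an exact isomorphism. Identify $\bar L_0$ with $L_0^*$, and write
$$L_z=\{w-\iota_w\varepsilon_z:\ w\in L_0\},\qquad\varepsilon_z\in\Gamma(\wedge^2L_0^*).$$
The form $\varepsilon_z$ is $C^0$-small, and it is a smooth function of the $1$-jet of $z$. Identify $\TT M$ with $L_0^*$ as real bundles, by $z\mapsto z|_{L_0}$, and consider the second order operator
$$\mathcal N(z)=d_0^*\varepsilon_z+d_0d_0^*(z|_{L_0}).$$

If $L_0$ were equal to $L$, then by \eqref{eq:lin} the linearization of $\mathcal N$ at $0$ would be the Laplacian of $d_L$, which has scalar symbol. The principal symbol depends continuously on the values of $L_0$. So the linearization is strongly elliptic once $L_0$ is close to $L$. With Dirichlet conditions, it is then a Fredholm operator from $W^r$ to $W^{r-2}$.

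Choose a finite-dimensional space $Q$ of analytic sections which is complementary to its range. The map $(z,q)\mapsto\mathcal N(z)+q$, with $q\in Q$, is a submersion at the origin. The image of any neighbourhood of the origin therefore contains an open set, and hence an analytic section. This gives an arbitrarily small $z$ for which $m=\mathcal N(z)$ is analytic. By ellipticity, $z$ is smooth in the interior of $D$.

Put $\varepsilon=\varepsilon_z$ and $h=d_0^*(z|_{L_0})$. Let $w_i$ be a local analytic frame of $L_0$, and put $w_i'=w_i-\iota_{w_i}\varepsilon$. Since $L_z$ is integrable, the pair $(\varepsilon,h)$ solves the first order system
$$\la[w_i',w_j'],w_k'\ra=0,\qquad d_0^*\varepsilon+d_0h=m .$$
This system is real analytic, because $L$ no longer appears in it. By \eqref{eq:bracket}, the terms of the first equation which contain derivatives of $\varepsilon$ are $-\cyc X_{w_i'}\big(\varepsilon(w_j,w_k)\big)$. The symbol of the linearization is thus as close as we wish to
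$$(\dot\varepsilon,\dot h)\mapsto\big(-\eta_0\wedge\dot\varepsilon,\ \dot h\,\eta_0-\iota_{\eta_0^\sharp}\dot\varepsilon\big),$$
where $\iota_{\eta_0^\sharp}$ is the adjoint of $\eta_0\wedge$. The two terms of the second component are orthogonal, and a form annihilated by both $\eta_0\wedge$ and its adjoint is zero. So the symbol is injective. By Remark \ref{rem:reg}, $\varepsilon$ is real analytic in the interior of $D$, and so is $L_z$.
\end{proof}

\end{document}
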